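# Quantizing noncompact real semisimple Lie groups: coproduct and Haar weight in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real semisimple Lie algebra and every $0<q<1$ we construct a von Neumann algebraic quantization of the corresponding real group, with coproduct and Haar weight. In general it is a quantum groupoid over a finite set. The $q$-deformed coordinate algebra acts faithfully and self-adjointly, and its translates generate the algebra of each fibre. For $SL(2n+1,\mathbb R)$, $SL(n,\mathbb H)$, $Spin(2n+1,1)$ and $E_{6(-26)}$, and for index two extensions of $Spin(2n,1)$ and $SL(4n+2,\mathbb R)$, we obtain locally compact quantum groups.

## 1. Introduction

Schmüdgen and Wagner [SW] construct Hilbert space representations and invariant integrals for the coordinate algebra of $SU_q(1,1)$. Behind their work lies a basic problem. Can the $q$-deformed coordinates of a noncompact real semisimple group be realized as operators, so that the coproduct makes sense and there is a Haar measure?

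**Previous results.**

* Compact and complex semisimple groups have such quantizations [LS, PW].
* Woronowicz [Wo] proved that $SU_q(1,1)$ does not exist in this sense. Following an idea of Korogodsky [Ko], Koelink and Kustermans [KK] quantized an index two extension of $SU(1,1)$.
* De Commer [DC2] recovered that example by the reflection technique of [DC1] (see also [En]). In [DC3] he proposed quantizing higher rank real groups as quantum groupoids by the same technique. The relevant compact quantum homogeneous spaces were analysed in [DC3, DM, DC4].
* The construction in [DC5] deforms the group C\*-algebra of any real form, but gives a coideal rather than a quantum group.
* For $|q|=1$, De Commer, Schrader, Shapiro and Voigt [DSSV] quantized the totally positive semigroup $SL^+(N,\mathbb R)$. De Commer, Janssens and Malfait [DJM] extended this to the split classical types.

To my knowledge, for real $q$ the extended $SU(1,1)$ was the only solved case among simple real groups that are neither compact nor complex. We treat all real forms.

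**Notation.** Let $G$ be a simply connected complex semisimple group with a real form $G_0$. Fix a compact form $G_c$ and a maximal torus $\mathbb T\subset G_c$. We use the weight and root lattices $P,Q$, the Weyl group $W$, the simple roots and fundamental weights $\alpha_i,\omega_i$ $(i\in I)$, and $\rho=\sum\omega_i$. Elements of $\mathbb T$ are viewed as characters of $P$. Let $\tau$ be the diagram involution in the outer class of the Cartan involution of $G_0$. For $x,y\in\mathbb T$ put
$$G_{xy}=\{g\in G:\ \tau(g)^*xg=y\}.$$

Choose $I_+\subset I$ consisting of one vertex from each two-element $\tau$-orbit. Define a projection $\nu\mapsto[\nu]$ of $P$ onto $\Lambda=(1-\tau)P$ by $[\omega_i]=\omega_i-\omega_{\tau i}$ for $i\in I_+$, and $[\omega_i]=0$ otherwise. Put
$$\Omega(\mu,\nu)=q^{(\mu,\,[\nu]-(\nu-\tau\nu)/2)}.$$

Let $\mathcal O^\Omega$ be the Drinfeld–Jimbo coordinate Hopf algebra $\mathcal O=\mathcal O_q(G)$ twisted by this bicharacter. Thus the product of elements with left and right weights $(\mu,\nu)$ and $(\mu',\nu')$ is multiplied by $\Omega(\mu,\mu')/\Omega(\nu,\nu')$. Let $u$ denote its matrices of coefficients.

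Suppose $\tau(x)x=\tau(y)y$ is central. Since $\Omega(\tau\mu,\tau\nu)=\Omega(\mu,\nu)^{-1}$, the relation
$$(u^\tau)^*xu=y$$
defines an involution on $\mathcal O^\Omega$. The resulting $*$-algebra $\mathcal O_{xy}$ deforms the coordinate algebra of $G_{xy}$. If $\tau=\mathrm{id}$, as for $SU(m,n)$ or $Sp(2n,\mathbb R)$, there is no twist and $\mathcal O_{xx}$ is the standard Hopf $*$-algebra.

A $*$-representation $\pi$ on a dense domain $\mathcal D$ is *self-adjoint* if $\mathcal D=\bigcap_a\operatorname{Dom}\pi(a)^*$.

**Theorem A.** *For every $G_0$ and $0<q<1$ there is a finite set $X\subset\mathbb T$, on which $\tau(x)x$ is a fixed central element, with $G_{xx}\cong G_0$ and $G_{xy}\ne\emptyset$ for $x,y\in X$. Restriction to $P^\tau$ maps $X$ bijectively onto a $W^\tau$-orbit. There are also*

* *a type I von Neumann algebra $N$,*
* *an injective, normal, coassociative $*$-homomorphism $\Delta:N\to N\bar\otimes N$,*
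* *a normal semifinite faithful weight $\varphi$,*
* *commuting partitions of unity $(s_x),(t_x)$, $x\in X$, by projections in the centralizer of $\varphi$,*

*with the following properties.*

**(a) Haar weight.** *$\Delta(s_xt_z)=\sum_y s_xt_y\otimes s_yt_z$. For $n\ge0$ with $\varphi(n)<\infty$,*
$$(\varphi\otimes\mathrm{id})\Delta(n)=\sum_x\varphi(t_xnt_x)t_x,\qquad(\mathrm{id}\otimes\varphi)\Delta(n)=\sum_x\varphi(s_xns_x)s_x .$$

**(b) Coordinates.** *Each $\mathcal O_{xy}$ has a faithful self-adjoint representation $\pi_{xy}$ on a dense domain $\mathcal D_{xy}$ in the range of $s_xt_y$. The closures $\overline{\pi_{xy}(a)}$ are affiliated with $N$.*

**(c) Coproduct.** *$\Delta(\overline{\pi_{xz}(a)})$ extends the operator $\bigoplus_y\pi_{xy}(a_{(1)})\otimes\pi_{yz}(a_{(2)})$ defined on $\bigoplus_y\mathcal D_{xy}\odot\mathcal D_{yz}$.*

**(d) Generation.** *Let $N_0$ be the von Neumann algebra generated by the closures in (b). Then the slices $(\mathrm{id}\otimes\omega)\Delta(s_xN_0)$, $\omega\in N_*$, generate $s_xNs_x$.*

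**(e) Formula.** *$\varphi=\operatorname{Tr}(|b|^2\,\cdot)$ for a normal semifinite faithful trace $\operatorname{Tr}$ on $N$. Here $b=\bigoplus\overline{\pi_{xy}(u^\rho_{+-})}$, and $u^\rho_{+-}$ is the (highest, lowest) coefficient of the irreducible module of highest weight $\rho$.*

Part (a) says that $N$ is a measured quantum groupoid with base $\mathbb C^X$ (see [Cr]). For $SU(1,1)$, the formula in (e) has the form of the invariant integral of [SW].

**Theorem B.** *(i) For $G_0=SL(2n+1,\mathbb R)$, $SL(n,\mathbb H)$, $Spin(2n+1,1)$ or $E_{6(-26)}$, the set $X$ is a point. So $(N,\Delta)$ is a unimodular locally compact quantum group in the sense of Kustermans and Vaes [KV].*

*(ii) For $G_0=Spin(2n,1)$ or $SL(4n+2,\mathbb R)$, one can take $X=\{x,\bar x\}$ so that $G_{xx}\cup G_{x\bar x}$ is a group containing $G_0$ with index two. Then $s_xNs_x$ carries a unimodular locally compact quantum group structure satisfying (b)–(e) for the coordinate algebra $\mathcal O_{xx}\oplus\mathcal O_{x\bar x}$.*

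For the remaining real forms we claim only a groupoid. When $\tau\neq\mathrm{id}$, the results concern the twisted algebra $\mathcal O^\Omega$.

The strategy follows De Commer's proposal. Sections 3 and 4 largely rederive, in the form needed here, structure found in [DM, DC4]. The main additions are a $\Lambda$-graded reflection construction that handles $\tau\ne\mathrm{id}$, and the construction of the coordinate operators.

## 2. Conventions and quoted results

Let $\mathcal U=U_q(\mathfrak g)$ be as in [DM], with $\hat\Delta E_i=E_i\otimes1+K_{\alpha_i}\otimes E_i$ and $E_i^*=F_iK_{\alpha_i}$. Then $S^2=\operatorname{Ad}K_{-2\rho}$. If $\mathscr R$ is the R-matrix of [DM], we use
$$R=\mathscr R_{21}^{-1}=q^{(\mathrm{wt},\mathrm{wt})}\Theta .$$
Here $\Theta$ lies in a completion of $\mathcal U(\mathfrak n^-)\otimes\mathcal U(\mathfrak n^+)$. It has constant term $1$ and a nonzero coefficient at each $F_i\otimes E_i$. We have
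$$R\hat\Delta=\hat\Delta^{op}R,\quad(\hat\Delta\otimes\mathrm{id})R=R_{13}R_{23},\quad(\mathrm{id}\otimes\hat\Delta)R=R_{13}R_{12},\quad R^*=R_{21}.$$

A *matrix over* an algebra $B$ is a natural family of elements of $\operatorname{End}(V)\otimes B$, where $V$ runs over the finite-dimensional unitary type 1 modules. The maps $\hat\Delta$ and $\tau$ act on the matrix leg, and subscripts $1,2$ number matrix legs. Entries refer to orthonormal weight bases. In an irreducible module, $+$ and $-$ denote the highest and lowest vectors. We regard $R$ and $\ell=R^{-1}$ as lower triangular matrices over $\mathcal U(\mathfrak b^+)$.

Give $\mathcal O$ its compact involution, and let $U$ be its unitary coefficient matrix. The two translation actions are $\mathfrak u\triangleright U=U\mathfrak u$ and $U\triangleleft\mathfrak u=\mathfrak uU$. We write $\mathrm{wt}$ for the right weight, that is, the weight for $\triangleright$. The relation $RU_1U_2=U_2U_1R$ says
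$$m\triangleleft\ell=U(\ell\triangleright m)U^{-1},\qquad m\in\mathcal O.\tag{1}$$
Let $M$ be the von Neumann algebra of this compact quantum group, with Haar state $h$.

We use four known results.

**(F1)** [Jo, HLT] $\mathcal O$ is a noetherian domain, spanned by the products $U^V_{j+}U^{V'}_{k-}$. Every nonzero $P\times P$-graded prime ideal contains some $U_{+-}$ or $U_{-+}$. These corner coefficients commute with each other.

**(F2)** [LS, RY] $M\cong B(\ell^2)\bar\otimes L^\infty(\mathbb T)$, and each $U_{+-}$ is normal and injective. There is a trace $\operatorname{tr}$ with $h=\operatorname{tr}(|U^\rho_{+-}|^2\cdot)$. The modular group of $h$ acts on weights $(\mu,\nu)$ by $q^{-2\mathrm it(\rho,\mu+\nu)}$.

**(F3)** [Ja] $P^\tau$ is the weight lattice of a root system $\Sigma$ with Weyl group $W^\tau$. Its simple roots $\alpha_J$ and fundamental weights $\omega_J=\sum_{i\in J}\omega_i$ are indexed by the $\tau$-orbits $J\subset I$. If $J=\{i\}$ then $\alpha_J=\alpha_i$. Otherwise $\alpha_J$ is $\alpha_i+\alpha_{\tau i}$ or twice that.

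Let $V_\mu$ be the irreducible module of *lowest* weight $-\mu$. For dominant $\mu\in P^\tau$, let $\tilde\tau$ implement $\tau$ on $V_\mu$ and fix the lowest vector. For $\tau$-stable $J\subset I$, let $V^J_\mu$ be the submodule generated by that vector under the Levi subalgebra $\mathcal U_J$. Then
$$\chi^J_\mu(\gamma)=\sum_{\nu\in P^\tau}\operatorname{tr}\big(\tilde\tau|V^J_\mu[-\nu]\big)\gamma(\nu),\qquad\gamma\in\operatorname{Hom}(P^\tau,\mathbb C^\times),$$
is given by Weyl's character formula for the corresponding subsystem $\Sigma_J$.

**(F4)** [BK; DM, §4] There are an invertible scalar matrix $\mathsf k$ and a central $\zeta\in G_c$ such that
$$\hat\Delta\mathsf k=\mathsf k_2R^\tau_{21}\mathsf k_1R_{21}^{-1},\qquad(\mathsf k^\tau)^*=\zeta\mathsf k .$$
The matrix $\mathsf k$ is continuous in $q\in(0,1]$, and its value at $q=1$ is an element $k_0\in G_c$. The map $\theta=\operatorname{Ad}(k_0^{-1})\circ\tau$ is the Cartan involution of a copy of $G_0$, and $\mathbb T$ is maximally split for it. If $t\in\mathbb T$ and $\epsilon=\theta(t)^{-1}t$ is central, then $\tau(t)^{-1}\mathsf kt=\epsilon\mathsf k$.

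Here is how (F4) relates to the sources. The $*$-compatible K-matrix of [DM] satisfies the first identity for $\mathscr R$, up to a sign cocycle. Extending the signs to a character of $P$ exhibits that cocycle as the coboundary of a central unitary. Removing this unitary and inverting gives $\mathsf k$.

The other assertions come from the explicit product formula. Its central, Cartan and braid group factors permute weight spaces and specialize to $k_0$. The remaining factor is the quasi K-matrix, which has weights in $(1-\theta)Q$ and specializes to $1$ (see [AV, §4]).

## 3. A compact quantum homogeneous space

Put $Z=(U^\tau)^*\mathsf kU$. By (F4) and $RU_1U_2=U_2U_1R$,
$$\hat\Delta Z=Z_2R_{21}^\tau Z_1R_{21}^{-1},\qquad(Z^\tau)^*=\zeta Z,\qquad\mathfrak u\triangleright Z=S(\tau\mathfrak u_{(1)})Z\mathfrak u_{(2)}.\tag{2}$$
So the entries of $Z$ span a $*$-algebra $\mathcal A\subset\mathcal O$. Let $A\subset M$ be its weak closure. The coproduct restricts to $\alpha:A\to A\bar\otimes M$, with $\alpha(Z)=(U^\tau)^*ZU$.

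By (2), $\ell_1\triangleright Z_2=R^\tau Z_2R^{-1}$. Combining (2) with $R\hat\Delta=\hat\Delta^{op}R$ gives the reflection equation $Z_1R^\tau Z_2R^{-1}=R_{21}^{-1}Z_2R_{21}^\tau Z_1$. Equivalently,
$$Z(\ell\triangleright a)=(R_{21}^\tau\triangleright a)Z,\qquad a\in\mathcal A.\tag{3}$$

Write $n(\nu)=(\nu,\nu-\tau\nu)$. For dominant $\lambda$, put $a_\lambda=q^{n(\lambda)/2}Z^{V_\lambda}_{--}$. This element generates the span of the entries of $Z^{V_\lambda}$ as a $\mathcal U$-module, because a highest vector tensored with a lowest vector is cyclic. In particular $a_\lambda\neq0$.

By (2), $a_\lambda$ has weight $\tau\lambda-\lambda$, its adjoint is a phase times $a_{\tau\lambda}$, and $a_\lambda a_\mu=a_{\lambda+\mu}$. The $(-,-)$ entry of (3) gives
$$a_\lambda a=q^{-(\lambda+\tau\lambda,\,\mathrm{wt}\,a)}aa_\lambda.\tag{4}$$

Since $h$ vanishes on nonzero weights, (4) gives $h(a_\lambda a)=h(aa_\lambda)$. Invariance of $h$ then yields
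$$h((\mathfrak u\triangleright a_\lambda)a)=h((S\mathfrak u\triangleright a)a_\lambda)=h(a(S^2\mathfrak u\triangleright a_\lambda)).$$
Hence
$$h(a'a)=q^{-2(\rho,\,\mathrm{wt}\,a')}h(aa'),\qquad a,a'\in\mathcal A.\tag{5}$$
So the modular group of $h|_A$ is a one-parameter subgroup of the $\mathbb T$-action.

Let $\mathcal A_{loc}$ be the Ore localization at the $a_\lambda$, and extend $\lambda\mapsto a_\lambda$ multiplicatively to $P$. Form $\mathcal B$ by adjoining commuting self-adjoint elements $K_\lambda$, $\lambda\in P$, that implement $K_\lambda\triangleright$.

**Lemma 1 (Gauss decomposition).** *There is a homomorphism $\mathcal U(\mathfrak b^+)\to\mathcal B$ with $K_\lambda\mapsto K_\lambda$ and $E_i\mapsto e_i\in a_{\omega_i}^{-1}\mathcal A$. The image $T^\circ$ of $R$ satisfies $(T^\circ)^{-1}aT^\circ=\ell\triangleright a$ and*
$$Z=(T^{\circ\tau})^*\,c\,T^\circ .$$
*Here $c$ is diagonal, with entry $c_\nu=q^{-n(\nu)/2}K_{-\tau\nu}a_{-\nu}K_{-\nu}$ at weight $\nu$.*

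*Proof.* In $V_{\omega_i}$, take the entry of (3) in the row of the lowest vector and the column of its image under $E_i$. With (4) this gives
$$E_i\triangleright a=e_ia-(K_{\alpha_i}\triangleright a)e_i,\tag{6}$$
where $e_i$ is $a_{\omega_i}^{-1}$ times a multiple of that entry of $Z$.

Let $s$ be a Serre polynomial in the $e_i$, of weight $\beta$. Serre elements are skew-primitive, so (6) gives $sa=(K_\beta\triangleright a)s$ on $\mathcal A$, hence on $\mathcal A_{loc}$. Taking $a=s$ gives $s^2=0$. As $\mathcal A_{loc}$ is a domain, $s=0$. So the homomorphism exists, and
$$\hat\Delta T^\circ=T^\circ_1T^\circ_2,\qquad(T^\circ)^{-1}aT^\circ=\ell\triangleright a,\qquad T^{\circ*}a(T^{\circ*})^{-1}=R_{21}\triangleright a.$$

Define $c$ by the claimed factorization. By (3), its entries commute with $\mathcal A$. An entry with row weight $\mu$ and column weight $\nu$ has weight $\nu-\tau\mu$. It commutes with $a_\rho$, and $K_{2\rho}a_\rho$ is central in $\mathcal B$. So it vanishes unless $(\rho,\nu-\mu)=0$.

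By (2), $\hat\Delta Z=Z_2(T_2^\circ)^{-1}Z_1T^\circ_2$. Hence $\hat\Delta c=c_1T^\circ_1c_2(T_1^\circ)^{-1}$. View $c$ as a linear map $\mathcal O\to\mathcal B$. Its values commute with the $e_i$, so
$$c(mm')=q^{(\nu,\,\nu'-\tau\mu')}c(m)c(m')$$
for $m,m'$ of weights $(\mu,\nu)$ and $(\mu',\nu')$.

Thus $c$ kills $U_{j+}U_{k-}$ unless $j=+$ and $k=-$. By (F1), $c$ kills the ideal generated by the weight spaces with $\mu\neq\nu$. Modulo this ideal the $U_{++}$ are unitary, so (F1) shows that the quotient is $\mathbb C[P]$. Therefore $c$ is diagonal, and $c_{\nu+\nu'}=q^{(\nu,\nu'-\tau\nu')}c_\nu c_{\nu'}$.

The stated expression for $c_\nu$ obeys the same rule. It is correct for antidominant $\nu$ by the definition of $a_{-\nu}$, and hence for all $\nu$. ∎

For dominant $\mu\in P^\tau$ and $\tau$-stable $J$, put
$$\hat a_\mu=q^{-2(\rho,\mu)}a_\mu,\qquad C^J_\mu=\operatorname{tr}_{V^J_\mu}(K_{2\rho}\tilde\tau Z).$$
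By (2), $C^J_\mu$ is $\mathcal U_J$-invariant. In particular $C^I_\mu$ is a scalar.

In a bounded $*$-representation of $\mathcal A$, call a unit vector $\xi$ a *top vector of character* $\gamma\in\operatorname{Hom}(P^\tau,\mathbb C^\times)$ if $\hat a_\mu\xi=\gamma(\mu)\xi$ for all $\mu$, and all $a_{\omega_i}e_i$ kill $\xi$. By (4), $\mathcal A_{loc}$ acts on $\mathcal A\xi$. Lemma 1 gives
$$\langle\xi,C^J_\mu\xi\rangle=\chi_\mu^J(\gamma).\tag{7}$$

Top vectors exist. Take a character of $C^*(a_\lambda)$ at which $|a_\rho|$ is maximal, and extend it to a state. By (4), every element whose weight $\beta$ has $(\rho,\beta)>0$ kills the GNS vector. By (7) with $J=I$, the characters of all top vectors lie in one $W^\tau$-orbit.

**Lemma 2.** *Let $\psi$ be a state on $A$ that is $\mathcal U_J$-invariant on $\mathcal A$. Suppose $\psi(C^J_\mu)=\chi^J_\mu(\gamma)$ for all $\mu$, where $\gamma$ is the character of a top vector. Then $\gamma\ne1$ on every root of $\Sigma_J$. The joint spectral measure of the $\hat a_\mu$ in the state $\psi$ is a constant multiple of*
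$$\sum_{w\in W(\Sigma_J)}\sum_\beta\operatorname{sgn}(w)\,\mathfrak p_J(\beta)\,\gamma'(\rho)\,\delta_{\gamma'},\qquad\gamma'=(w\gamma)\,q^{2(\beta,\cdot)}.\tag{8}$$
*Here $\mathfrak p_J$ is Kostant's partition function for the positive roots $\Phi_J^+$ of $\mathcal U_J$.*

*Proof.* By invariance, the compression of $(\mathrm{id}\otimes\psi)(\tilde\tau Z)$ to $V_\mu^J$ commutes with $\mathcal U_J$. So it is the scalar $\psi(a_\mu)$. The quantum dimension formula gives
$$\psi(\hat a_\mu)=\chi^J_\mu(\gamma)\prod_{\beta\in\Phi^+_J}\frac{1-q^{2(\rho,\beta)}}{1-q^{2(\mu+\rho,\beta)}}$$
for all dominant $\mu\in P^\tau$, including $\mu=0$.

Weyl's formula, differentiated if $\gamma$ is singular, writes $\chi^J_\mu(\gamma)$ as a sum of terms $f_{\gamma'}(\mu)\gamma'(\mu)$ over the orbit of $\gamma$. The $f_{\gamma'}$ are nonzero polynomials, and they are constant exactly when $\gamma$ is regular.

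Each $\hat a_\mu$ is a phase times a self-adjoint operator, so the joint spectrum lies in a product of real lines. Since $\zeta$ is central, this product contains the orbit of $\gamma$. Expanding the denominators produces a compactly supported distribution on it with the same moments as the spectral measure. The two are therefore equal.

At an orbit point where $|\gamma'(\rho)|$ is maximal, only one term contributes. It must have order zero, so $\gamma$ is regular. Weyl's formula now gives (8). ∎

Apply Lemma 2 to $\psi=h$ and $J=I$. Since $h$ is faithful, the $a_\lambda$ are injective in $A$, and the $\hat a_\mu$ have pure point joint spectrum. Only finitely many atoms have $|\gamma'(\rho)|>\varepsilon$. Moreover, for some $m$,
$$h\big(1_{|a_\rho|\le\varepsilon}\big)=O(\varepsilon|\log\varepsilon|^m).\tag{9}$$

By (4), the phase of $a_\lambda$ is central in $A$. Define central unitaries $z_\kappa$ of weight $\kappa\in\Lambda$, multiplicative in $\kappa$, by
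$$z_{\omega_i-\omega_{\tau i}}=\operatorname{phase}(a_{-\omega_i}),\qquad i\in I_+.$$
Let $X$ index the finitely many characters $\gamma_x$ of top vectors in $L^2(A,h)$. Let $p_x\in A$ be the projection onto the span of the top vectors of character $\gamma_x$. It is $\mathbb T$-invariant. Write $1_x$ for its central support.

**Lemma 3.** *The $1_x$ are orthogonal with sum $1$, and $p_x\mathcal Ap_x=\operatorname{span}\{z_\kappa p_x\}$.*

*Proof.* By Lemma 1, $p_xZp_y$ is diagonal with entries proportional to $p_xa_{-\nu}p_y$. This gives orthogonality and the formula. If $1-\sum1_x\neq0$, choose a joint eigenvector in its range with maximal $|a_\rho|$. By (4) it is a top vector, which is a contradiction. ∎

Let $V_x=\mathcal Ap_x\subset L^2(A)$, with closure $H_x$. It is a weight-graded $\mathcal B$-module. By Lemma 1 it is spanned by products of the $e_i^*$ applied to the $z_\kappa p_x$. In particular its weight spaces are finite-dimensional.

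On $V_x$ we have
$$a_{-\nu}=x(\nu)\,r_x(\nu)^{-1}z_{\nu-\tau\nu}K_{\nu+\tau\nu},$$
where $r_x$ is a positive $\tau$-invariant character and $x\in\mathbb T$. We call this element $x$ the *label*. Section 4 shows that it determines the index. The unitary part of $\gamma_x$ is $x^{-1}|_{P^\tau}$.

Put $T=T_x=DT^\circ$, where $D$ is diagonal with entries $D_\nu=q^{n(\nu)/4}r_x(\nu)^{-1/2}z_{[\nu]}$. Then $c_\nu=D_{\tau\nu}^*x(\nu)D_\nu$. Using $K_\mu z_\kappa=q^{(\mu,\kappa)}z_\kappa K_\mu$, we obtain on $V_x$
$$Z=(T^\tau)^*xT,\qquad T^{-1}aT=\ell\triangleright a,\qquad T_1T_2=\Omega\,\hat\Delta T.\tag{10}$$
By (2), $\tau(x)x=\zeta^{-1}$.

One may multiply $\kappa\mapsto z_\kappa1_x$ by a unitary character of $\Lambda$. This changes $x$ without changing $x|_{P^\tau}$, and all our arguments allow it.

## 4. The base

**Proposition 4.** *The map $x\mapsto x|_{P^\tau}$ is a bijection of $X$ onto a $W^\tau$-orbit. We have $G_{xx}\cong G_0$ and $G_{xy}\ne\emptyset$. The ratio $h(p_x)/r_x(\rho)$ is independent of $x$.*

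*Proof.* Let $J$ be a $\tau$-orbit, with simple reflection $w_J$. Since $\tau(x)x$ is central, $x(\alpha_J)=\pm1$, and the value is $1$ if $|J|=2$. We first prove two statements.

1. If $x(\alpha_J)=-1$, then $w_J\gamma_x=\gamma_y$ for some $y\in X$.
2. If $x(\alpha_J)=1$, then $\gamma_x(\alpha_J)>1$.

Let $A^J\subset A$ be the fixed algebra of the quantum Levi subgroup. Let $\Pi_J$ project onto the common kernel of the homogeneous $a\in\mathcal A$ with $(\rho-\omega_J,\mathrm{wt}\,a)>0$. These elements span a $\mathcal U_J$-module. Each finite-dimensional submodule has a basis $(b_k)$ with $\sum b_k^*b_k$ invariant, so $\Pi_J\in A^J$.

The space $\Pi_JH_y$ is generated from the $z_\kappa p_y$ by the $e_i^*$ with $i\in J$. By (6) and (7), $C^J_\mu$ acts on it as $\chi^J_\mu(\gamma_y)$. These characters separate $w_J$-orbits, so
$$\Pi=\Pi_J\sum_{\gamma_y\in\{\gamma_x,\,w_J\gamma_x\}}1_y$$
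lies in $A^J$. Lemma 2 applies to the state $h(\Pi\cdot\Pi)/h(\Pi)$.

In case 1, the characters $\gamma_x$ and $w_J\gamma_x$ have different unitary parts. So (8) has an atom at $w_J\gamma_x$. All joint eigenvalues on $H_x$ have the unitary part of $\gamma_x$, so a second index $y$ must occur.

In case 2, call the two orbit points $\gamma_\pm$, with $\gamma_+(\alpha_J)>1$. Suppose first that $|J|=1$. Then (8) is a difference of two series, starting at $\gamma_+$ and $\gamma_-$. The atom at $\gamma_+$ is not cancelled, so the second series is negative. Positivity forces it to cancel, and the cancellation is exact. Thus $\gamma_-$ has no mass. Since $\gamma_x$ has mass, $\gamma_x=\gamma_+$.

Now suppose $J=\{i,\tau i\}$ has two elements. Put $f_\varepsilon=1_x1_{|a_\rho|\geq\varepsilon}$. For $a$ of weight $-\alpha_i$, formulas (4)–(6) give
$$h(f_\varepsilon(E_i\triangleright a))=h((f_\varepsilon-f_{\varepsilon'})e_ia),\qquad\varepsilon'=q^{-(\alpha_i,\alpha_i)}\varepsilon .$$
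Since $|a_{\omega_i}|^2=|a_{\omega_i}a_{\omega_{\tau i}}|\ge\mathrm{const}\,|a_\rho|$, we have $\|(f_\varepsilon-f_{\varepsilon'})e_i\|=O(\varepsilon^{-1/2})$. The $f_\varepsilon$ lie in the centralizer of $h|_A$, so by (9) the right side tends to $0$.

Thus $h(1_x\cdot)$ is invariant under $E_i$ for $i\in J$. Being Hermitian and $\mathbb T$-invariant, it is $\mathcal U_J$-invariant. Hence $1_x\in A^J$, and Lemma 2 applies with $\Pi=\Pi_J1_x$. It shows that $\gamma_+$ occurs in $H_x$, so $\gamma_x=\gamma_+$. This proves 1 and 2.

Statement 1 shows that the restricted labels fill an orbit. For injectivity we claim that $\gamma_x(\beta)>1$ for every positive $\beta\in\Sigma$ with $x(\beta)=1$. We use induction on height, for all $x$ at once.

For simple $\beta$ this is statement 2. Otherwise write $\beta=w_J\beta+k\alpha_J$, with $k>0$ and $w_J\beta$ positive. If $x(\alpha_J)=1$, use statement 2 and induction. If $x(\alpha_J)=-1$, use statement 1 and apply induction to $w_J\gamma_x$ and $w_J\beta$. This proves the claim.

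By Steinberg's theorem, the stabilizer of $x|_{P^\tau}$ is the Weyl group of $\{\beta\in\Sigma:x(\beta)=1\}$. By the claim, $\gamma_x$ is the unique dominant orbit point with its unitary part. This gives injectivity.

It also shows that $\gamma_x$ maximizes $|\gamma(\rho)|$ among those orbit points. So only one term of (8), for $J=I$, contributes at $\gamma_x$. Hence $h(p_x)$ is proportional to $|\gamma_x(\rho)|$, and thus to $r_x(\rho)$.

Finally, applying the counit gives $\chi^I_\mu(\gamma_x)=\operatorname{tr}_{V_\mu}(K_{2\rho}\tilde\tau\mathsf k)$. By (F4), the orbit of $\gamma_x$ is continuous in $q\in(0,1]$. Its unitary part ranges over a finite set, so it is constant.

Every element of $G_c$ is twisted conjugate, under $k\mapsto\tau(g)^{-1}kg$, to an element of $\mathbb T$. Two elements of $\mathbb T$ are twisted conjugate when their restrictions to $P^\tau$ are $W^\tau$-conjugate. Evaluating at $q=1$ therefore shows that each $x\in X$ is twisted conjugate to $k_0$. By (F4), this proves the assertions about $G_{xy}$. ∎

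## 5. The coproduct and the Haar weight

This section uses only the coaction $\alpha$, formula (5), the unitaries $z_\kappa$ and Lemma 3. We call $[\mathrm{wt}]\in\Lambda$ the *degree*.

### A tensor category

Let $\mathcal C$ be the category of normal $M$-modules $\mathcal K$ with a compatible $\Lambda\times\Lambda$-grading. Compatibility means that elements of weights $(\mu,\nu)$ have bidegree $([\mu],[\nu])$. Write $s_\kappa,t_\kappa$ for the projections of the two gradings.

These objects are the normal modules over $\tilde M=M\rtimes(\hat\Lambda\times\hat\Lambda)$. This algebra is type I, since $M$ is type I and the group is compact. Every object embeds in a multiple of the regular object $\mathcal K_0$. The coproduct of $M$ defines an associative product
$$\mathcal K\boxtimes\mathcal K'=\bigoplus_\kappa t_\kappa\mathcal K\otimes s_\kappa\mathcal K',$$
and hence a coproduct $\Delta$ on $\tilde M$.

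The dual weight of $h$ is $\tilde h=\sum h_{\kappa\lambda}$, where the normal states $h_{\kappa\lambda}$ are given by $h_{\kappa\lambda}(ms_{\kappa'}t_{\lambda'})=\delta_{\kappa\kappa'}\delta_{\lambda\lambda'}h(m)$. It satisfies
$$(\tilde h\otimes\mathrm{id})\Delta(m)=\sum_\lambda\tilde h(t_\lambda mt_\lambda)t_\lambda,\qquad m\in\tilde M_+.\tag{11}$$
Indeed, fix $\kappa$. The maps $\sum_\lambda(h_{\kappa\lambda}\otimes\mathrm{id})\Delta$ and $\sum_\lambda h_{\kappa\lambda}(\cdot)t_\lambda$ are bounded and normal. They agree on the elements $ms_{\kappa'}t_{\lambda'}$ by invariance of $h$. Summing over $\kappa$ gives (11).

### Construction of $N$

Let $\mathcal H$ be a normal $A$-module graded by degree. Then so is $\mathcal H\boxtimes\mathcal K=\bigoplus_\kappa\mathcal H^\kappa\otimes s_\kappa\mathcal K$, with action $\alpha$ and grading $(t_\kappa)$.

Put $\hat p_y=p_y/h(p_y)^{1/2}\in H_y$. By Lemma 3, the map $a\hat p_y\otimes v\mapsto av$ is a unitary
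$$\bigoplus_yH_y\otimes p_y\mathcal H^0\to\mathcal H .$$
In particular,
$$H_x\boxtimes\mathcal K=\bigoplus_yH_y\otimes F_{xy}\mathcal K,\qquad F_{xy}\mathcal K:=\alpha(p_y)(H_x\boxtimes\mathcal K)^0.\tag{12}$$

For $v\in F_{xy}\mathcal K$, let $\iota_v:H_y\to H_x\boxtimes\mathcal K$ be the morphism $\xi\mapsto\xi\otimes v$. The maps $v\otimes v'\mapsto(\iota_v\otimes1)v'$ give natural, associative unitaries
$$\bigoplus_yF_{xy}\mathcal K\otimes F_{yz}\mathcal K'\to F_{xz}(\mathcal K\boxtimes\mathcal K').\tag{13}$$

Put $F=\bigoplus F_{xy}$, with grading projections $s_x,t_y$. Define $N$ as the algebra of bounded natural endomorphisms of $F$. Equivalently, $N$ is the commutant of $\operatorname{End}(\mathcal K_0)$ on $F\mathcal K_0$. Let $L$ be the corresponding algebra for the functor $\mathcal K\mapsto\mathcal K\oplus F\mathcal K$. Its diagonal corners are $\tilde M$ and $N$.

Evaluate $n\in L$ on $\mathcal K\boxtimes\mathcal K'$, transport the result by (13), and extend by zero. This operator is natural in $\mathcal K$ and $\mathcal K'$. By the commutation theorem for tensor products, it is an element $\Delta(n)\in L\bar\otimes L$.

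The map $\Delta$ is a normal $*$-homomorphism. It is coassociative because (13) is associative. It maps $N$ into $N\bar\otimes N$ and has the stated values on $s_xt_z$.

### Orthogonality relations

Choose an orthonormal weight basis $(\xi_j)$ of $H=\bigoplus H_x$, with $\xi_j\in V_{x(j)}$, containing each $\hat p_y=\xi_{o_y}$. Let $|j|$ be the degree of $\xi_j$. Put
$$d_j=h(p_{x(j)})\,q^{-2(\rho,\mathrm{wt}\,\xi_j)},\qquad f_{jk}=h(p_{x(j)})\,\xi_j\xi_k^*\in A.$$
On vectors of degree $|k|$, the element $f_{jk}$ acts as $|\xi_j\rangle\langle\xi_k|$. Hence $\sum_{|j|=\kappa}f_{jj}=1$ for each $\kappa$. By (5),
$$h(f_{jk})=\delta_{jk}d_j,\qquad h(a)=\sum_{|j|=\kappa}d_j\langle\xi_j,a\xi_j\rangle.\tag{14}$$
It follows that $a\mapsto(d_j^{1/2}a\xi_j)_{|j|=\kappa}$ is a unitary $L^2(A)\to\bigoplus_{|j|=\kappa}H_{x(j)}$.

Using (12), define $g_{jk}\in L$ by
$$\xi_j\otimes s_{|j|}\eta=\sum_k\xi_k\otimes g_{jk}\eta,\qquad\eta\in\mathcal K .$$
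Then $g_{jk}=s_{x(j)}t_{x(k)}g_{jk}s_{|j|}t_{|k|}$ and
$$g_{jk}^*g_{j'k'}=s_{|j|}t_{|k|}\,\langle\xi_j|\alpha(f_{kk'})|\xi_{j'}\rangle\,s_{|j'|}t_{|k'|}.\tag{15}$$
So $\tilde h(g_{jk}^*g_{jk})=d_k>0$, and every $F_{xy}\mathcal K_0$ is nonzero. By (12) and (13),
$$\sum_kg_{jk}^*g_{j'k}=\delta_{jj'}s_{|j|},\qquad\sum_jg_{jk}g_{jk'}^*=\delta_{kk'}t_{x(k)},\qquad\Delta(g_{jl})=\sum_kg_{jk}\otimes g_{kl}.\tag{16}$$

**Lemma 5.** *The elements $\check g_{kj}=(d_j/d_k)^{1/2}g_{jk}$ satisfy (16), with $s$ and $t$ interchanged and $\Delta$ replaced by $\Delta^{op}$.*

*Proof.* The third identity is immediate. The first follows from (14), (15) and $(h\otimes\mathrm{id})\alpha=h(\cdot)1$. It says that $\check g$ defines an isometry into $\bigoplus_js_{x(j)}F\mathcal K$. The second identity says that this isometry is onto.

Suppose $(v_j)$ is orthogonal to its range. Then $\sum_{|j|=\kappa}d_j^{1/2}g_{jk}^*v_j=0$ for all $\kappa$ and $k$.

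Since $\alpha(\mathcal A)(1\otimes\mathcal O)=\mathcal A\odot\mathcal O$, the vectors $\alpha(a)(1\otimes\eta)$ are total in $L^2(A)\otimes\mathcal K$. Apply the unitary following (14) and project onto the balanced subspaces. This shows that the vectors
$$\Big(d_j^{1/2}\sum_ka\xi_k\otimes g_{jk}\eta\Big)_{|j|=\kappa}$$
are total in $\bigoplus_{|j|=\kappa}H_{x(j)}\boxtimes\mathcal K$. The vector $(\sum_y\hat p_y\otimes t_yv_j)_{|j|=\kappa}$ is orthogonal to all of them. So every $v_j$ vanishes. ∎

### Proof of Theorem A(a)

The isometry $v\mapsto\sum_{y,j}\delta_y\otimes\xi_j\otimes g_{j,o_y}^*v$ embeds $F\mathcal K$ in $\ell^2(X)\otimes H\otimes\mathcal K$. It identifies $L$ with a corner of
$$B\big(\mathbb C\oplus(\ell^2(X)\otimes H)\big)\bar\otimes\tilde M.$$
In particular $N$ is type I. Give the larger algebra the weight $\operatorname{Tr}(\varrho\,\cdot)\otimes\tilde h$, where $\varrho=1\oplus\operatorname{diag}((d_jd_{o_y})^{-1})$.

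By (15) and (F2), $g_{jk}^*g_{j'k'}$ is a modular eigenvector with eigenvalue $(d_jd_k/d_{j'}d_{k'})^{\mathrm it}$. So the corner projection lies in the centralizer. The weight therefore restricts to a normal semifinite faithful weight $\Phi$ on $L$, and
$$\sigma^\Phi_t(g_{jk})=(d_jd_k)^{-\mathrm it}g_{jk}.$$
Put $\varphi=\Phi|_N$. By (16) and Lemma 5, the $s_x$ and $t_x$ lie in its centralizer.

On matrices over $L$, perturb $\operatorname{Tr}\otimes\Phi$ by $\operatorname{diag}(d_j^{-1})$ on the $\tilde M$-corner and by $\operatorname{diag}(d_j)$ on the $N$-corner. The partial isometry with $(k,j)$ entry $g_{jk}$ lies in the centralizer of this weight. Hence every bounded positive matrix $(n_{kk'})$ over $N$ satisfies
$$\sum_jd_j^{-1}\tilde h\Big(\sum_{k,k'}g_{jk}^*n_{kk'}g_{jk'}\Big)=\sum_kd_k\,\varphi(t_{x(k)}n_{kk}t_{x(k)}).\tag{17}$$

Now let $n\ge0$ have finite weight. Put $m=(\varphi\otimes\mathrm{id})\Delta(n)$, an element of the extended positive cone, and put $m_0=\sum_x\varphi(t_xnt_x)t_x$. For finitely supported scalars $(\lambda_l)$, let $g_j=\sum_l\lambda_lg_{jl}$. Then $\Delta(g_j)=\sum_kg_{jk}\otimes g_k$, and
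$$\begin{aligned}\sum_kd_k\,g_k^*mg_k&=\sum_jd_j^{-1}(\tilde h\otimes\mathrm{id})\Delta(g_j^*ng_j)\\&=\sum_ld_l|\lambda_l|^2\varphi(t_{x(l)}nt_{x(l)})\,t_{|l|}\\&=\sum_kd_k\,g_k^*m_0g_k .\end{aligned}$$
The first equality is (17) applied to slices of the matrix $\big((1\otimes g_k^*)\Delta(n)(1\otimes g_{k'})\big)$. The second is (11) followed by (17). The third is Lemma 5.

By polarization, the closed quadratic forms of $1\otimes m$ and $1\otimes m_0$ agree on the span of the vectors $(d_k^{1/2}g_k\eta)_k$. By Lemma 5, this span is dense in $\bigoplus_ks_{x(k)}F\mathcal K$. Since $m_0$ is bounded, $s_yms_y=s_ym_0s_y$ for all $y$.

Also $m$ commutes with the $s_y$, because $(1\otimes s_y)\Delta(1)=(t_y\otimes1)\Delta(1)$ and $t_y$ lies in the centralizer. Hence $m=m_0$. The same argument with $\check g$ proves the other invariance formula.

If $\ker\Delta$ were nonzero, it would contain a nonzero positive element of finite weight. This contradicts invariance, so $\Delta$ is injective. ∎

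## 6. The coordinate operators

Call a vector of $H_x\otimes\mathcal K$ *smooth* if it lies in the domain of every $K_\lambda\otimes1$. Smooth vectors form a Fréchet space in which $V_x\odot\mathcal K$ is dense. The algebra $\mathcal B\odot\mathcal O$ and the $z_\kappa$ act continuously on it, because $a_\lambda^{-1}$ is a multiple of some $z_\kappa K_\mu$.

Consider the invertible matrix
$$Y=T_xU .$$
An entry of $T_x$ with column weight $\nu$ has degree $[\nu]$. So the entries of $Y$ commute with the projection onto $H_x\boxtimes\mathcal K$. An entry of $Y$ with column weight $\nu$ raises the degree there by $[\nu]$.

We will factor $Y=\Gamma T_y$ along (12). The entries of $\Gamma$ will be the coordinates.

Let $\mathcal F=\sum_y\mathcal Ap_y\mathcal A$. It is an $\mathcal A_{loc}$-bimodule, so (6) defines an action of $\mathcal U(\mathfrak b^+)$ on it. Since $e_ip_y=0$, this action preserves $p_y\mathcal A$.

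**Lemma 6.** *For $f\in\mathcal A+\mathcal F$, the operator $\alpha(f)$ acts continuously on smooth vectors, and*
$$\alpha(f)Y=Y\alpha(\ell\triangleright f),\qquad Y_{jl}\,\alpha(f)=\sum_k\alpha(R_{kl}\triangleright f)Y_{jk}.\tag{18}$$

*Proof.* For $f\in\mathcal A$, formulas (1) and (10) give
$$T^{-1}\alpha(f)T=U\alpha(\ell\triangleright f)U^{-1}\tag{19}$$
as sesquilinear forms on $V_x\odot\mathcal K$.

By (5) and (6), $h$ is $\mathcal U(\mathfrak b^+)$-invariant on $\mathcal F$. Hence $h(a(\mathfrak u\triangleright f))=h((S^{-1}\mathfrak u\triangleright a)f)$ for $a\in\mathcal A$ and $f\in\mathcal F$. So the isotypic projections $A\to\mathcal A$ commute with the action. The Peter–Weyl partial sums $f_n\in\mathcal A$ of $f$ therefore satisfy $\mathfrak u\triangleright f_n\to\mathfrak u\triangleright f$ in $L^2(A)$.

Since $(\mathrm{id}\otimes h)\alpha=h(\cdot)1$, each map $f\mapsto\langle\xi|\alpha(f)|\xi'\rangle$ is bounded from $L^2(A)$ to $L^2(M)$. Left and right multiplication by elements of $\mathcal O$ is also $L^2$-bounded. So (19) passes to $f\in\mathcal F$.

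The diagonal entries of (19) show that every $K_{-\nu}\alpha(f)K_\nu$ is bounded. This gives continuity, and then the first formula in (18). The second follows from $\ell R=1$. ∎

### Construction

Let $\mathcal D_{xy}$ be the space of smooth vectors in $F_{xy}\mathcal K$. It is dense by Lemma 6.

By (18), $Y$ preserves the smooth vectors in the range of $\alpha(p_y)$. For an entry with column weight $\nu$, put
$$\Gamma_{jk}=\alpha(D_\nu^{-1}p_y)\,Y_{jk}:\mathcal D_{xy}\to\mathcal D_{xy},$$
where $D$ is the diagonal factor of $T_y$. Then
$$Y_{jl}=\sum_k(T_y)_{kl}\otimes\Gamma_{jk}\qquad\text{on }V_y\odot\mathcal D_{xy}.\tag{20}$$
Indeed, the two sides agree on $\hat p_y\otimes\mathcal D_{xy}$, because $T_y\hat p_y=D\hat p_y$. Both sides also obey the second rule in (18) for $f\in\mathcal A$.

By (10), $Y_1Y_2=\Omega\hat\Delta Y$. Substituting (20) and cancelling $T_y$ gives
$$\Gamma_1\Gamma_2=\Omega(\hat\Delta\Gamma)\Omega^{-1}.$$
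So $\pi_{xy}(u)=\Gamma$ defines a unital representation of $\mathcal O^\Omega$.

Next, $(Y^\tau)^*xY=\alpha(Z)$, and $\alpha(Z)$ acts on $V_y$ as $(T_y^\tau)^*yT_y$. Cancelling $T_y$ in this identity of forms gives $(\Gamma^\tau)^*x\Gamma=y$. Since $\Gamma$ is invertible, $\pi_{xy}$ is a $*$-representation of $\mathcal O_{xy}$.

The construction commutes with morphisms of $\mathcal C$, and the closures commute with direct sums. So for $\mathcal K_0$ the closures are affiliated with $N$. For any other object they are the images of these under the corresponding normal representation of $N$.

### Proof of (b)

*Self-adjointness.* Let $v\in F_{xy}\mathcal K$ lie in every $\operatorname{Dom}\pi_{xy}(a)^*$. For smooth $\psi\in H_x\boxtimes\mathcal K$, formula (18) gives
$$\langle v,Y_{jl}\psi\rangle=\sum_k\langle v,Y_{jk}\,\alpha(\ell_{kl}\triangleright p_y)\psi\rangle .$$
Each vector $\alpha(\ell_{kl}\triangleright p_y)\psi$ is smooth and lies in the range of $\alpha(p_y)$. Only one of its degree components contributes. By (20), the right side equals $\sum_k\langle v,\Gamma_{jk}v_k\rangle$ with $v_k\in\mathcal D_{xy}$ and $\|v_k\|\le\mathrm{const}\|\psi\|$.

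So $\psi\mapsto\langle v,Y_{jl}\psi\rangle$ is bounded. The same holds on all smooth vectors of $H_x\otimes\mathcal K$, because $Y$ commutes with the balancing projection. Since $T=YU^{-1}$, it also holds for the diagonal entries $D_\nu K_\nu$ of $T$. Thus $v$ is smooth.

*Faithfulness.* Let $\mathcal I$ be the kernel of $\pi_{xy}$ for $\mathcal K_0$. It is the common kernel for all objects. We can modify an object in two ways.

* Replace $U$ by $tUt'$, where $t,t'\in\mathbb T$ are trivial on $\Lambda$. Conjugating by the action of $t$ on $H_x$ shows that $\Gamma$ becomes $t\Gamma t'$.
* Shift the left or right grading by $\kappa\in\Lambda$. Conjugating by $z_\kappa\otimes1$ or by $\alpha(z_\kappa)$ shows that $\Gamma$ becomes $K_{\pm\kappa}\Gamma$ or $\Gamma K_{\pm\kappa}$.

These scalings separate the weights in $P\times P$. So $\mathcal I$ is bigraded, and is therefore also an ideal of $\mathcal O$. If $\mathcal I\ne0$, it contains a product of its minimal primes, which are bigraded and nonzero. By (F1) it then contains a product of corner coefficients.

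However, $Y_{+-}=T_{++}U_{+-}$ is injective by (F2), so $\pi_{xy}(u_{+-})$ is injective. Each $u_{-+}$ is a multiple of the adjoint of some $u_{+-}$, and commutes with it up to a nonzero scalar. So it too acts injectively. Hence $\mathcal I=0$. ∎

### Proof of (c)

Let $v\in\mathcal D_{xy}(\mathcal K)$ and $v'\in\mathcal D_{yz}(\mathcal K')$. By (20),
$$Y_{jl}\,\iota_v=\sum_k\iota_{\Gamma_{jk}v}(T_y)_{kl}\qquad\text{on }V_y.$$
Also $(T_x)_{jk}=\sum_lS^{-1}(U_{lk})Y_{jl}$. Taking $j=k$ shows that $\iota_v\otimes1$ maps smooth vectors continuously to smooth vectors. So $(\iota_v\otimes1)v'\in\mathcal D_{xz}(\mathcal K\boxtimes\mathcal K')$.

The matrix $Y$ for $\mathcal K\boxtimes\mathcal K'$ is $T_xUU'$, where primes refer to $\mathcal K'$. We have
$$(T_xUU')_{jl}(\iota_v\otimes1)v'=\sum_k(\iota_{\Gamma_{jk}v}\otimes1)(T_yU')_{kl}v'.$$
Now apply $D_\nu^{-1}p_z$, which commutes with the morphisms $\iota\otimes1$. Under (13) we obtain
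$$\pi_{xz}(u_{jl})(v\otimes v')=\sum_k\Gamma_{jk}v\otimes\Gamma'_{kl}v' .$$
By the definition of $\Delta$, this is (c). ∎

### Proof of (d)

Let $r\in B(s_xF\mathcal K_0)$ commute with the slices. It suffices to show that $r$ is induced by an endomorphism of $\mathcal K_0$, since such operators commute with $s_xNs_x$.

Slicing $\Delta(s_x)$ shows that $r$ commutes with the $t_y$. By (12) it defines an operator $\tilde r=\bigoplus_y1\otimes t_yr$ on $\mathcal H=H_x\boxtimes\mathcal K_0$. Let $\mathcal E\subset\mathcal H$ be the span of the smooth vectors of pure degree.

*Step 1: $\tilde r$ preserves $\mathcal E$ and commutes with $Y$ there.* For any $\mathcal K'$, the operator $r\otimes1$ commutes with the closed coordinate operators on $F_{xz}(\mathcal K_0\boxtimes\mathcal K')$. By self-adjointness it preserves $\mathcal D_{xz}$.

Put $\alpha^{(2)}=(\alpha\otimes\mathrm{id})\alpha$. For $f\in\mathcal F$, the operator $\alpha^{(2)}(f)$ sends smooth vectors of pure degree into $\bigoplus_zV_z\odot\mathcal D_{xz}$. So $(\tilde r\otimes1)\alpha^{(2)}(f)$ sends them to smooth vectors. By (18) and (20),
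$$(\tilde r\otimes1)\,\alpha^{(2)}(f)\,YU'=YU'\,(\tilde r\otimes1)\,\alpha^{(2)}(\ell\triangleright f).$$

Let $\mathcal K'$ run through $L^2(M)$ with all shifts of its left grading. Then these statements hold on $\mathcal E\odot\mathcal O$. Choose $f$ with $h(f)=1$. Slicing the last leg with $h$ shows first that $\tilde r\mathcal E\subset\mathcal E$.

Now multiply the displayed identity on the right by $U'^{-1}$ and slice with $h$. This gives $\tilde rY=Y\tilde rB$ on $\mathcal E$, where $B$ does not depend on $r$. The case $r=1$ shows that $B=1$.

*Step 2: $\tilde r$ comes from $\mathcal K_0$.* Step 1 also applies to $r^*$. So $\tilde r$ commutes with the entries of $YY^*=T_xT_x^*$.

In a module of highest weight $\lambda$, the $(+,+)$ entry is a positive multiple of $K_{2\lambda}$. So $\tilde r$ commutes with the weight projections of $H_x$. The entries just below it show that $\tilde r$ commutes with the degree zero operators $z_{-[\alpha_i]}e_i$ and their adjoints.

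Together with the weight projections, these operators act irreducibly on each $H_x^\kappa$, because the weight space $\mathbb Cz_\kappa p_x$ is cyclic. Hence $\tilde r$ is the restriction of $1\otimes r_0$, for some $r_0$ preserving both gradings.

Step 1 now reads $T_x[r_0,U]=0$. So $r_0$ commutes with $U$, and it is an endomorphism of $\mathcal K_0$. ∎

### Proof of (e)

The trace in (F2) is invariant under both torus actions, so its dual weight on $\tilde M$ is a trace. Amplify it and restrict it to the corner $N$. With respect to the resulting trace, the density of $\varphi$ on $F_{xy}\mathcal K$ is the restriction of
$$h(p_x)^{-1}h(p_y)^{-1}\,K_{2\rho}\otimes|U^\rho_{+-}|^2 .$$
By the definition of $\Gamma$,
$$\|\pi_{xy}(u^\rho_{+-})v\|^2=r_x(\rho)^{-1}r_y(\rho)^{-1}\|(K_\rho\otimes U^\rho_{+-})v\|^2,\qquad v\in\mathcal D_{xy}.$$
The domain $\mathcal D_{xy}$ is invariant under the imaginary powers of the density, so it is a core for its square root. By Proposition 4, the density is therefore a constant multiple of $|b|^2$. Rescaling the trace completes the proof of Theorem A. ∎

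## 7. Proof of Theorem B

**(i)** By Proposition 4, $X$ is a point exactly when $x(\alpha_i)=1$ for every $\tau$-fixed vertex $i$. This says that the Vogan diagram of $\operatorname{Ad}(x^{-1})\circ\tau$ has no painted vertex, which holds for the listed groups [Kn, Ch. VI]. When $X$ is a point, Theorem A(a) gives the Kustermans–Vaes axioms, with one weight invariant on both sides.

**(ii)** In these cases $\Sigma$ has type $B$, and $x=-1$ exactly on its short roots. So $X$ has two elements. Their restrictions to $P^\tau$ differ by the central element $\epsilon=-1$ of $G$. For $SL(4n+2)$ this uses $\epsilon(\omega_{2n+1})=-1$.

It follows that $\epsilon k_0$ is twisted conjugate to $k_0$. So $\epsilon=\theta(k)^{-1}k$ for some $k\in G_c$. By the Cartan decomposition of $G_c$, we may take $k=t\in\mathbb T$.

By (F4), left translation by $t$ restricts to an automorphism $\Xi$ of $A$ with $\Xi(Z)=\epsilon Z$. It has order two and preserves $h$. It satisfies $\alpha\Xi=(\Xi\otimes\mathrm{id})\alpha$ and exchanges $p_x$ and $p_{\bar x}$.

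Normalize the $z_\kappa$ to be $\Xi$-invariant, as permitted at the end of Section 3. Then $\bar x=\epsilon x$, so $G_{xx}\cup G_{x\bar x}$ is a group. The unitary $\Xi:H_x\to H_{\bar x}$ intertwines $T_x$ and $T_{\bar x}$. It therefore identifies $F_{\bar x\bar x}$ with $F_{xx}$, and $F_{\bar xx}$ with $F_{x\bar x}$, together with their coordinate representations.

The fixed algebra $A^\Xi$ has all the properties used in Section 5, with the single projection $p_x+p_{\bar x}$. So Section 5 yields a unimodular locally compact quantum group. Its functor is $F_{xx}\oplus F_{x\bar x}$, so its algebra is $s_xNs_x$. Its Haar weight is a multiple of the restriction of $\varphi$.

Its tensor structure is (13) composed with the identifications above. Hence properties (b)–(e) carry over. ∎

For $SU(1,1)$, this last step is De Commer's construction [DC2] of the Koelink–Kustermans quantum group from the quantum projective plane.
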